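# Ramanujan-type congruences: a classification in integral weight, and Serre's density question

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raum characterized Ramanujan-type congruences for integral weight cusp forms, modulo an odd prime, on progressions of prime-power step. We give a Hecke criterion for all weakly holomorphic forms of integral weight, all moduli and all progressions. In half-integral weight we prove an analogous criterion for odd moduli and steps $p^m$, outside a set containing $O(x^{1/3+\varepsilon})$ primes $p\le x$. This answers a question of Serre in every weight, in particular for the partition function. The main new tool is a determinant argument. It shows that a holomorphic half-integral weight form not supported on finitely many square classes modulo an odd prime has $\gg X^{2/3}(\log X)^{-5/3}$ nonzero coefficients up to $X$.

## 1. Introduction

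Let $f=\sum a(f;n)q^n\in M_k^!(\Gamma_1(N))$ be a weakly holomorphic modular form of weight $k\in\frac12\mathbb Z$, where $4\mid N$ if $k\notin\mathbb Z$. Its coefficients are assumed to lie in a number field $K$ and to be integral at the primes dividing a nonzero ideal $\mathfrak m$. We say that $f$ *has a congruence on* $M\mathbb Z+\beta$ if
$$a(f;Mn+\beta)\equiv0\pmod{\mathfrak m}\qquad\text{for all }n\in\mathbb Z .$$
This can be tested on each prime-power factor of $\mathfrak m$. So, except in Theorem 3, $\mathfrak m$ is a power of a prime above a rational prime $\ell$.

Put $f_{\beta,M}=\sum_{n\equiv\beta\ (M)}a(f;n)q^n$. Let $\mathcal T(f)$ be the set of squarefree integers $t$ such that $a(f;ts^2)\not\equiv0\pmod{\mathfrak m}$ for some $s\ge1$.

### Previous results

Raum [R1, Theorems A and B] treats integral weight cusp forms modulo an odd prime. He proves that congruences with $M$ prime to $\ell N$ are Hecke stable. He characterizes them by Hecke eigenvalues when $M$ is a power of one prime and $f$ is a generalized eigenform. For weakly holomorphic forms he obtains structure results and necessary conditions.

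In [R2] he treats cusp forms of half-integral weight, and hence integral weight modulo 2. There a congruence either comes from Hecke eigenvalues or implies congruences of cube-free step, and the latter are left undetermined.

Serre asked (see the introduction of [R1]) whether
$$P(f,M,m)=\{p\text{ prime}: f\text{ has a congruence on }Mp^m\mathbb Z+\beta\text{ for some }\beta\}$$
has a density. Raum proved this for integral weight cusp forms modulo an odd prime [R1, Corollary C]. To my knowledge the question has remained open for the partition function $p(n)$, that is, for $f=1/\eta(24\tau)$. In that case Ono [On] showed that $P(f,\ell,4)$ has positive upper density for $\ell\ge5$.

The cube-free alternative for $p(n)$ includes congruences $p(\ell Q^rn+\beta)\equiv0\pmod\ell$ with $Q$ prime and $r\le2$, studied in [ABR]. Ahlgren and Beckwith [AB] proved that, outside trivial cases, such $Q$ have density zero when $r=1$. For $r=2$, [ABR] gives necessary conditions and computations.

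Finally, Bellaïche, Green and Soundararajan [BGS] showed that a half-integral weight form that is nonconstant modulo $\ell$ has $\gg\sqrt X/\log\log X$ nonzero coefficients up to $X$. Dicks [Di] suggested that only forms with finite $\mathcal T(f)$ come close to this bound.

### New results

**Theorem 1.** *Let $k\in\mathbb Z$, and let $M\geq1$ and $\beta$ be arbitrary. Write $M=M_0M_1$, where $M_1$ is the largest divisor of $M$ prime to $\ell N$. Put*
$$F=f_{\beta,M_0},\qquad \Sigma=\{p:\ v_p(\beta)<v_p(M_1)\},\qquad d=\prod_{p\in\Sigma}p^{v_p(\beta)} .$$
*Then $f$ has a congruence on $M\mathbb Z+\beta$ if and only if the applicable condition below holds.*

- *(a) If $\Sigma=\emptyset$: $F\equiv0\pmod{\mathfrak m}$.*
- *(b) If $\Sigma\ne\emptyset$ and $\ell$ is odd: $T_dF$ is constant modulo $\mathfrak m$.*
- *(c) If $\Sigma\ne\emptyset$ and $\ell=2$: every $t\in\mathcal T(T_dF)$ is a positive divisor of $2N$ and satisfies $\left(\frac{t\beta/d}{p}\right)=-1$ for some $p\in\Sigma$.*

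*When the congruence holds, $F$ is congruent to a holomorphic form, $2T_dF$ is constant modulo $\mathfrak m$, and $T_rF$ has a congruence on $M_1\mathbb Z+\beta$ for every prime $r\nmid\ell N$.*

Raum's criterion is recovered by expanding $\sum_e T_{p^e}X^e=(1-T_pX+\chi(p)p^{k-1}X^2)^{-1}$ around an eigenvalue of $T_p$. The extra congruences allowed in (c) do occur, since $\Delta\equiv\sum_{n\ge0} q^{(2n+1)^2}\pmod 2$.

For $k=\lambda+\frac12$, a prime $p\nmid\ell N$ and $\sigma\in\{0,\pm1\}$, define operators
$$P_0^\sigma=1,\qquad P_1^\sigma=T_{p^2}-\sigma\left(\tfrac{-1}{p}\right)^{\lambda}p^{\lambda-1}\langle p\rangle,\qquad P_{j+1}^\sigma=T_{p^2}P_j^\sigma-p^{2\lambda-1}\langle p^2\rangle P_{j-1}^\sigma .$$

**Theorem 2.** *Let $k\notin\mathbb Z$ and let $\ell$ be odd. There is a set of primes $\mathcal E$, depending only on $f$ and $\mathfrak m$, with $O_\varepsilon(x^{1/3+\varepsilon})$ elements up to $x$, such that the following holds for all $p\notin\mathcal E$, all $m\ge1$ and all $\beta$.*

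- *(a) If $p^m\mid\beta$, then $f$ has a congruence on $p^m\mathbb Z+\beta$ if and only if $f\equiv0\pmod{\mathfrak m}$.*
- *(b) Otherwise put $j=\lfloor v_p(\beta)/2\rfloor$ and $\sigma=\left(\frac{\beta/p^{2j}}{p}\right)$. Then $f$ has a congruence on $p^m\mathbb Z+\beta$ if and only if $\mathcal T(P_j^\sigma f)$ is finite and contains no $t$ with $t/\beta\in\mathbb Q_p^{\times2}$.*

A function of $p$ is *frobenian* if, outside finitely many primes, it depends only on the Frobenius class of $p$ in some finite Galois extension of $\mathbb Q$. A set of primes is frobenian if its indicator function is.

**Theorem 3 (Serre's question).** *Let $\mathfrak m$ be any nonzero ideal. If $k\notin\mathbb Z$, assume that the part of $\mathfrak m$ above $2$ divides $2$; every prime modulus is allowed. Then $P(f,M,m)$ has a rational natural density for all $M,m\ge1$. It is frobenian if $k\in\mathbb Z$. In general it differs from a frobenian set in $O_\varepsilon(x^{1/3+\varepsilon})$ primes up to $x$.*

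The exponent $1/3$ comes from the next theorem, which confirms Dicks's suggestion.

**Theorem 4.** *Let $f$ be holomorphic of weight $k\notin\mathbb Z$, let $\ell$ be odd, and suppose $\mathcal T(f)$ is infinite. Then*
$$\#\{n\le X: a(f;n)\not\equiv0\ (\mathrm{mod}\ \mathfrak m)\}\gg X^{2/3}(\log X)^{-5/3}.$$

**Corollary 5.** *Let $\ell\ge5$ be prime.*

1. *At most $O_{\ell,\varepsilon}(x^{1/3+\varepsilon})$ primes $Q\le x$ admit a congruence $p(\ell Q^2n+\beta)\equiv0\pmod\ell$ that is not contained in one of Ramanujan's three congruences. The same bound therefore holds for step $\ell Q$.*
2. *We have $\#\{n\le X:\ell\nmid p(n)\}\gg_\ell X^{2/3}(\log X)^{-5/3}$.*

**Scope.** We do not prove that $\mathcal E$ is finite. In Theorem 1, the primes dividing $\ell N$ enter through the sieved form $F$; congruences at those primes can be manufactured at will by sieving. For the complementary problem of step $\ell$ with $\ell$ varying, see [WW]. For the parity of $p(n)$, which Corollary 5 does not cover, see [LW].

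**Borrowed ideas.** The use of the $q$-expansion principle in Lemmas 2.2 and 3.1 follows Radu [Rad]; see also [AK, R1]. Exchanging primes by Chebotarev's theorem goes back to Serre [Se] and Ono–Skinner [OS]. Lemma 5.2 is a version of relations in [ABR, R2], and the density-zero argument after it is as in [AB]. Applying Sturm's bound to $U_pf$ is the idea of Kohnen and Ono [KO]. It produces one nonzero coefficient for each $p$; our determinant argument produces $\gg p$.

## 2. Preliminaries

Let $v$ be a valuation of $\overline{\mathbb Q}$ extending that of the prime dividing $\mathfrak m$. Write $x\equiv y$ if $v(x-y)\ge v(\mathfrak m)$. We enlarge $K$ whenever convenient, and $\mathcal O$ denotes the valuation ring of $v$ in $K$. Put $e(z)=e^{2\pi iz}$.

For a series $g$, let $v(g)$ be the least valuation of a coefficient. Call $g$ *integral* if $v(g)\ge0$. In that case $\bar g$ is its reduction modulo the maximal ideal of $v$, and $\operatorname{ord}g$ is the least exponent of $q$ occurring in $\bar g$.

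In half-integral weight, $g|\gamma$ is defined on $\Gamma_0(4)$ using the theta multiplier. For other $\gamma\in\mathrm{SL}_2(\mathbb Z)$ it is defined up to a root of unity, which will not matter. The diamond operator $\langle d\rangle$ is the action of an element of $\Gamma_0(N)$ with lower right entry $d$. For $p\nmid N$, the Hecke operators in weights $k\in\mathbb Z$ and $k=\lambda+\frac12$ are given respectively by
$$a(T_pf;n)=a(f;pn)+p^{k-1}a(\langle p\rangle f;n/p),\tag{1}$$
$$a(T_{p^2}f;n)=a(f;p^2n)+\left(\tfrac{(-1)^\lambda n}{p}\right)p^{\lambda-1}a(\langle p\rangle f;n)+p^{2\lambda-1}a(\langle p^2\rangle f;n/p^2).\tag{2}$$
In integral weight, $a(T_df;n)=a(f;dn)$ when $(d,n)=1$. We also put $U_df=\sum a(f;dn)q^n$.

**Standing assumption.** *We have $\ell\mid N$, $N\ge3$, and $M_k^!(\Gamma_1(N))$ contains an eta quotient $\vartheta$.*

This can be arranged by enlarging $N$. If $4\mid N$, take $\vartheta=\theta^{2k}$, where $\theta=\sum_{n\in\mathbb Z} q^{n^2}$. If $k\in\mathbb Z$, we may instead include any prime $w\equiv-1\pmod{24}$ in $N$ and take $\vartheta=(\eta(\tau)\eta(w\tau))^k$.

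We use two facts about integral models of modular curves.

**(Q)** *If $g\in M_k^!(\Gamma(L))$ has coefficients in a number field and $\ell^b\,\|\,L$, then $v(g|\gamma)=v(g)$ for all $\gamma\in\Gamma_0(\ell^b)$.*

This is the $q$-expansion principle [DR, VII.3.12], applied to $g^2\Delta^e$ for large $e$.

**(C)** *Fix $B$ and representatives of the cusps of $\Gamma(N)$. For all large $n$, the expansions modulo $q^B$ at these cusps can be prescribed arbitrarily in $\mathbb Z[\zeta_N][[q^{1/N}]]$ by a form in $M_{12n}(\Gamma(N))$ all of whose expansions lie in this ring.*

Indeed, let $\mathcal X$ be the normalization of the projective $j$-line over $\mathbb Z[\zeta_N]$ in $X(N)$. Its completion along $j=\infty$ is a disjoint union of copies of $\operatorname{Spf}\mathbb Z[\zeta_N][[q^{1/N}]]$, one for each cusp [KM, 10.9.1]. The pullback of $\mathcal O_{\mathbb P^1}(1)$ to $\mathcal X$ is ample, and sections of its $n$th power give integral forms of weight $12n$. So (C) follows from Serre vanishing.

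Put $\mu=[\mathrm{SL}_2(\mathbb Z):\Gamma_1(N)]/12$. For $L$ prime to $N$, put $\Gamma_L=\Gamma_1(N)\cap\Gamma(L)$. We identify $\Gamma_1(N)/\Gamma_L$ with $\mathrm{SL}_2(\mathbb Z/L)$.

**Lemma 2.1.** *If $g\in M_k(\Gamma_L)$ and $v(g)=0$, then the average of $\operatorname{ord}(g|\gamma)$ over $\gamma\in\mathrm{SL}_2(\mathbb Z/L)$ is at most $k\mu$.*

*Proof.* The product of all the $g|\gamma$ is a form on $\Gamma_1(N)$. Its reduction is nonzero by (Q). By Sturm's theorem [St], applied to its fourth power, its order is at most $\mu$ times its weight. ∎

Let $V=V_k(N)$ be the image in $(\mathcal O/\mathfrak m)[[q]]$ of the forms in $M_k(\Gamma_1(N))$ with coefficients in $\mathcal O$. It is a finite module. By (Q), (1) and (2), the diamond operators and the Hecke operators at $p\nmid N$ act on it.

**Lemma 2.2.** *For every $M$ we have $f_{\beta,M}\in M_k^!(\Gamma_1(NM^2))$, and*
$$v(f_{\beta,M})=v\big((\langle d\rangle f)_{\beta d^{-2},M}\big)\qquad\text{whenever }(d,NM)=1.$$
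*In particular, let $(M,N)=1$. If $f$ has a congruence on $M\mathbb Z+\beta$, then every $\langle d\rangle f$ has one on $M\mathbb Z+u^2\beta$ for every unit $u$ modulo $M$.*

*Proof.* We have $f_{\beta,M}=M^{-1}\sum_{x\bmod M}e(-x\beta/M)f(\tau+x/M)$. Let $\gamma\in\Gamma_0(NM^2)$ have bottom row $(c,d)$. Then
$$\begin{pmatrix}1&x/M\\0&1\end{pmatrix}\gamma=\gamma'\begin{pmatrix}1&d^2x/M\\0&1\end{pmatrix},$$
where $\gamma'\in\Gamma_0(NM^2)$ has bottom row $(c,d')$ and $d'\equiv d\pmod{c/M}$. So $\gamma$ and $\gamma'$ give the same diamond operator at level $N$. When $4\mid N$ they also have the same theta multiplier. Hence $f_{\beta,M}|\gamma=(\langle d\rangle f)_{\beta d^{-2},M}$, and (Q) applies. If $(M,N)=1$, the residues of $d$ modulo $M$ and $N$ can be chosen independently. ∎

**Lemma 2.3.** *If $p\nmid N$ and $h\in V$ satisfies $U_{p^m}h=0$ for some $m$, then $h=0$.*

*Proof.* Let $(T,U)$ be $(T_p,U_p)$ or $(T_{p^2},U_{p^2})$, according to the weight. By (1) and (2), for $i\ge1$ we have
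$$U^iT=U^{i+1}+U^{i-1}D,$$
where $D$ is a unit times a diamond operator. Let $W\subset V$ consist of the elements killed by a power of $U$. By Lemma 2.2, $DW=W$, so the identity gives $TW\subset W$. Since $W$ is finite, there is a least $i\ge0$ with $U^iW=0$. If $i\ge1$, the identity gives $U^{i-1}W=0$, a contradiction. So $W=0$. ∎

**Lemma 2.4** (cf. [Se, OS]). *Let $k\ge3$.*

1. *If $k\in\mathbb Z$, there is a finite Galois extension $L/\mathbb Q$, unramified at the primes $p\nmid N$, such that for these $p$ the action of each $T_{p^e}$ on $V$ depends only on $e$ and the Frobenius class of $p$. If this class is trivial, then $T_p=2$ on $V$.*
2. *If $k\notin\mathbb Z$, the action of $T_{p^2}$ on $V$ is a frobenian function of $p$.*

*Proof.* (1) The space $M_k(\Gamma_1(N))$ has a basis of integral simultaneous eigenforms. The eigenvalues of $T_p$ and $p^{k-1}\langle p\rangle$ on each are the trace and determinant of Frobenius in a two-dimensional $\ell$-adic representation unramified outside $N$. For some $c$, the $\mathcal O$-span of this basis contains $\ell^c$ times every integral form. So the eigenvalues modulo $\ell^c\mathfrak m$ determine the action on $V$. Let $L$ be the field cut out by the representations modulo $\ell^c\mathfrak m$.

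(2) The Shimura lifts, indexed by squarefree $t\geq1$, map holomorphic forms of weight $k$ to holomorphic forms of weight $2k-1$; see [Sh], and [LZ] for forms that are not cuspidal. Each lift intertwines $T_{p^2}$ with $T_p$ for all but finitely many $p$. The $t$th lift determines all the coefficients $a(f;ts^2)$, so finitely many lifts are jointly injective on $M_k(\Gamma_1(N))$. This space therefore has an eigenbasis whose eigenvalues are those of integral weight eigenforms. Now argue as in (1). ∎

## 3. A congruence forces holomorphy

Let $\ell^a\,\|\,N$. Call $\gamma\in\mathrm{SL}_2(\mathbb Z)$, and the cusp $\gamma\infty$, *good* if $\gamma\in\Gamma_0(\ell^a)$. In this section **$f$ has a congruence on $M\mathbb Z+\beta$ with $(M,N)=1$**.

**Lemma 3.1.** *For every good $\gamma$, the principal part of $f|\gamma$ is $\equiv0$.*

*Proof.* Suppose not. Let $\nu<0$ be the least exponent having a coefficient $\not\equiv0$ in some $f|\gamma$ with $\gamma$ good. Let it be attained at $\gamma_0$, with first column $(a_0,c_0)$. Since $\Gamma(N)$ surjects onto $\mathrm{SL}_2(\mathbb Z/M)$, we may assume $(c_0,M)=1$. Choose $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with first column $(Ma_0,c_0)$. It is good.

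By hypothesis,
$$g(\tau):=\sum_{b=0}^{M-1}e(-b\beta/M)f\Big(\frac{\tau+b}{M}\Big)=Mf_{\beta,M}(\tau/M)\equiv0 .$$
The level of $g$ divides $N$ times a power of $M$, so $g|\gamma\equiv0$ by (Q).

Write
$$\begin{pmatrix}1&b\\0&M\end{pmatrix}\gamma=\gamma_b\begin{pmatrix}A_b&B_b\\0&M/A_b\end{pmatrix},\qquad\gamma_b\in\mathrm{SL}_2(\mathbb Z).$$
The left side has first column $(Ma_0+bc_0,Mc_0)$. Thus $A_b=\gcd(b,M)$, every $\gamma_b$ is good, and for $b=0$ we can use the given $\gamma_0$.

The $b$th summand of $g|\gamma$ is obtained from $f|\gamma_b$ by multiplying coefficients by units and exponents by $A_b^2/M$. For $b=0$ it has a coefficient $\not\equiv0$ at $q^{M\nu}$. For $b\neq0$, all its coefficients $\not\equiv0$ have exponent at least $A_b^2\nu/M>M\nu$. So $g|\gamma\not\equiv0$, a contradiction. ∎

**Proposition 3.2.** *There is an integral $f'\in M_{k'}(\Gamma_1(N))$, with $k'\ge3$ and $k'-k\in12\mathbb Z$, such that $f'\equiv f$. Moreover $T_df'\equiv T_df$ for all $d$ prime to $N$ if $k\in\mathbb Z$, and $P_j^\sigma f'\equiv P_j^\sigma f$ for all $p\nmid N$, $j$ and $\sigma$ if $k\notin\mathbb Z$.*

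*Proof.* We first remove the poles at the cusps that are not good, as in [Tr]. The form $E=\Delta(\tau)^{\ell^a}/\Delta(\ell^a\tau)$ on $\Gamma_0(\ell^a)$ is congruent to $1$ modulo $\ell$. At a cusp with denominator $c$, its leading exponent is $\ell^a-\gcd(c,\ell^a)^2/\ell^a$. So $E$ is holomorphic and vanishes at every cusp that is not good.

For large $i$, the form $f_1=fE^{\ell^i}$ satisfies $f_1\equiv f$ and has poles only at good cusps. Its principal parts there are $\equiv0$ by Lemma 3.1. Its weight is $k'=k+12n$, where $n=(\ell^a-1)\ell^i$.

Fix $e$ so large that $f\Delta^e/\vartheta$ is holomorphic. Then $\Phi=f_1\Delta^e/\vartheta$ lies in $M_{12(n+e)}(\Gamma(N))$. Let $o_\gamma$ be the leading exponent of $(\Delta^e/\vartheta)|\gamma$; it does not depend on $i$. The terms of $\Phi|\gamma$ with exponent below $o_\gamma$ come from the principal part of $f_1|\gamma$. They vanish if $\gamma$ is not good. They are $\equiv0$ if $\gamma$ is good, because $(\Delta^e/\vartheta)|\gamma$ is then integral by (Q).

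For large $i$, (C) provides a form $\Psi$ with these same initial terms at every cusp, such that $\Psi$ is a linear combination of integral forms with coefficients in $\mathfrak m\mathcal O$. Then
$$f_2=(\Phi-\Psi)\vartheta/\Delta^e$$
is holomorphic on $\Gamma(N)$, and $f_2\equiv f$. Let $f'=N^{-1}\sum_{b\bmod N}f_2(\tau+b)$. This is the part of $f_2$ with integral exponents. It lies in $M_{k'}(\Gamma_1(N))$, and $f'\equiv f$.

Finally, (Q) gives $\langle d\rangle f'\equiv\langle d\rangle f_1\equiv\langle d\rangle f$ for all $d$. For large $i$ we have $p^{12n}\equiv1$ for all $p\ne\ell$. The last assertion follows by repeated use of (1) or (2). ∎

## 4. Proof of Theorem 1

The congruence for $f$ on $M\mathbb Z+\beta$ is equivalent to one for $F$ on $M_1\mathbb Z+\beta$. So replace $(f,N,M)$ by $(F,NM_0^2,M_1)$.

We then arrange the standing assumption while keeping $(M,N)=1$. If $\ell=2$, multiply $N$ by $4$. Otherwise multiply $N$ by $\ell$ and by a prime $w\equiv-1\pmod{24}$ not dividing $M$. For $\ell=2$, the squarefree divisors of the new $N$ are those of the original $2N$. Put $b=\beta/d$.

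**Sufficiency.** Case (a) is clear, so let $\Sigma\neq\emptyset$. If $n\equiv\beta\pmod M$, then $n=dn'$ with $n'\equiv b\not\equiv0\pmod p$ for all $p\in\Sigma$. Hence $n'\ne0$ and $a(f;n)=a(T_df;n')$. In case (b), this is $\equiv0$. In case (c), the squarefree part $t$ of $n'$ satisfies $\left(\frac{tb}p\right)=1$ for all $p\in\Sigma$. So $t\notin\mathcal T(T_df)$, and the coefficient is again $\equiv0$.

**Necessity.** By Proposition 3.2 we may assume that $f$ is holomorphic of weight at least $3$.

Suppose $p^m\,\|\,M$ with $m\geq 1$ and $p^m\mid\beta$. The form $f_{\beta,M/p^m}$ has level prime to $p$ and is killed modulo $\mathfrak m$ by $U_{p^m}$. By Lemma 2.3 it is $\equiv0$. We may thus remove from $M$ all primes outside $\Sigma$. This proves (a).

Let $\Sigma\neq\emptyset$. Put $h=T_df\in V$ and $M'=M/d$. The prime divisors of $M'$ are exactly those in $\Sigma$, and $b$ is a unit modulo $M'$. The form $h$ has a congruence on $M'\mathbb Z+b$. By Lemma 2.2,
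$$a(h;n)=0\quad\text{whenever } n\in b\,(\mathbb Z/M')^{\times2}.\tag{3}$$

Take $L$ from Lemma 2.4. The fields $L$ and $\mathbb Q(\zeta_{M'})$ have no ramified prime in common, so they are linearly disjoint. By Chebotarev's theorem, every Frobenius class in $L$ is attained by infinitely many primes in any prescribed unit class modulo $M'$.

Let $n>0$. Write $n=n_0\prod r_i^{e_i}$, where $n_0$ is composed of primes dividing $N$ and the $r_i\nmid N$ are distinct primes. Choose distinct primes $r_i'\nmid NM'$ with the same Frobenius classes as the $r_i$, and put $n'=n_0\prod r_i'^{\,e_i}$. Then
$$a(h;n)=a\Big(\prod T_{r_i^{e_i}}h;\,n_0\Big)=a\Big(\prod T_{r_i'^{\,e_i}}h;\,n_0\Big)=a(h;n').\tag{4}$$
The residues of the $r_i'$ modulo $M'$ are at our disposal. If some $e_i$ is odd, we can place $n'$ in the class (3). Therefore
$$a(h;n)=0\quad\text{if }n>0\text{ and }v_r(n)\text{ is odd for some prime }r\nmid N.\tag{5}$$

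Now let $r\nmid N$ be any prime and let $n>0$. Choose a prime $r'\nmid nN$ in the Frobenius class of $r$. By (5),
$$a(T_rh;n)=a(T_{r'}h;n)=a(h;r'n)=0 .$$
So $T_rh$ is constant. By sufficiency, $T_rf$ has the same congruence as $f$. Taking $r$ with trivial Frobenius shows that $2h$ is constant. This proves (b).

Finally let $\ell=2$, and suppose $a(h;n)\ne0$ with $n=ts^2>0$ and $t$ squarefree. By (5), $t\mid N$ and all the $e_i$ are even. So the integer $n'$ in (4) is prime to $M'$ and has squarefree part $t$. By (3), $tb$ is not a square modulo $M'$. As $M'$ is odd, $\left(\frac{tb}p\right)=-1$ for some $p\in\Sigma$. This proves (c). ∎

## 5. Exceptional primes in half-integral weight

In Sections 5 and 6, $k=\lambda+\frac12>0$, $\ell$ is odd, and $4\ell\mid N$. Put $\kappa=k\mu$.

Let $\widetilde V$ be the set of reductions modulo $\mathfrak m$ of all forms $g\in M_k(\Gamma_L)$, for all $L$ prime to $N$, that have coefficients in $\mathcal O$ and satisfy $g|\gamma\equiv g$ for every $\gamma\in\Gamma_1(N)$. This is an $\mathcal O/\mathfrak m$-module containing $V$. Its elements have integral exponents, because $g(\tau+1)\equiv g(\tau)$ and $\ell\nmid L$.

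**Lemma 5.1.** *The module $\widetilde V$ is finite.*

*Proof.* Let $g$ be as above, and suppose that $g\not\equiv0$ but all its coefficients with exponent at most $\kappa$ are $\equiv0$. Divide $g$ by a coefficient of least valuation. All conjugates of the resulting form have the same reduction, of order greater than $\kappa$. This contradicts Lemma 2.1. So an element of $\widetilde V$ is determined by its coefficients up to $q^\kappa$. ∎

We need some notation at a prime $p\nmid N$. Let $\Gamma^0(p)$ be the group of matrices in $\mathrm{SL}_2(\mathbb Z)$ whose upper right entry is divisible by $p$. For $h\in M_k(\Gamma_1(N))$, put
$$g(\tau)=(U_ph)(\tau/p)=\sum_u c(u)q^{u/p},\qquad c(u)=a(h;pu).\tag{6}$$
The form $U_ph$ has character $\left(\frac{4p}{\cdot}\right)$ on $\Gamma_1(N)\cap\Gamma_0(p)$ [Sh, Proposition 1.5]. The substitution $\tau\mapsto\tau/p$ changes the theta multiplier by the same character. Hence $g\in M_k(\Gamma_1(N)\cap\Gamma^0(p))$.

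So for $x\in\mathrm{SL}_2(\mathbb F_p)$, the form $g|x$ depends only on the first row of $x$, viewed in $\mathbb P^1(\mathbb F_p)$. Put
$$\mathsf t=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \mathsf s=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The conjugates of $g$ are $g_b=g|\mathsf t^b$ for $b\in\mathbb F_p$, and $g_\infty=g|\mathsf s$. They satisfy
$$g_\infty|\mathsf t=g_\infty,\qquad g_0|\mathsf s=g_\infty,\qquad g_b|\mathsf s=g_{-1/b}\ \ (b\ne0),\qquad g_b|\operatorname{diag}(z^{-1},z)=g_{z^2b}.$$
For $r\in\mathbb F_p$, put
$$g^{(r)}=\sum_{u\equiv r\ (p)}c(u)q^{u/p}=\frac1p\sum_b e(-rb/p)\,g_b .$$
The last relation and (Q) give
$$v(g^{(r)})=v(g^{(rz^2)})\qquad(z\in\mathbb F_p^\times).\tag{7}$$

**Lemma 5.2.** *Let $p\nmid N$. Suppose $h\in V$ has a congruence on $p^m\mathbb Z+\beta$, where $v_p(\beta)\le1$ and $v_p(\beta)<m$. Then there is $H\in\widetilde V$ with*
$$a(H;n)=\left(\tfrac np\right)a(h;n)\qquad\text{for all }n\text{ prime to }p.\tag{8}$$

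*Proof.* If $p\nmid\beta$, Lemma 2.2 shows that $a(h;n)=0$ whenever $\left(\frac np\right)=\left(\frac\beta p\right)$. Take $H=-\left(\frac\beta p\right)h$.

Now let $\beta=pr$ with $p\nmid r$. Let $h_1$ be a form lifting $\langle p\rangle^{-1}h$, and define $g$ from $h_1$ by (6). By Lemma 2.2, $g^{(rz^2)}\equiv0$ for all $z\in\mathbb F_p^\times$. Applying $\mathsf s$ and (Q) gives
$$g_\infty+\sum_{b\ne0}e(-rz^2b/p)\,g_{-1/b}\equiv0 .$$
The form $g_\infty$ has integral exponents. Fix $u$ prime to $p$, take the coefficient of $q^{u/p}$, and replace $b$ by $b/z$. We obtain
$$c(u)\sum_{y\in\mathbb F_p}\nu(y)e(-zy/p)\equiv0,\qquad \nu(y)=\#\{b\in\mathbb F_p^\times: rb+u/b=y\}.$$
Suppose the sum were a nonunit for every $z\ne0$. By Fourier inversion, $\nu$ would be constant modulo $\ell$. Since $0\le\nu\le2<\ell$, it would be constant. This is impossible because $\sum_y\nu(y)=p-1$. Hence $c(u)\equiv0$ for all $u$ prime to $p$.

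It follows that $g\equiv U_{p^2}h_1$ and $g|\mathsf t\equiv g$. By (Q), the $x\in\mathrm{SL}_2(\mathbb F_p)$ with $g|x\equiv g$ form a subgroup. It contains $\mathsf t$ and the lower triangular matrices, so it is the whole group. Thus $U_{p^2}h_1$ reduces to an element of $\widetilde V$. By (2), the reduction of
$$\left(\tfrac{-1}{p}\right)^\lambda p^{1-\lambda}\,(T_{p^2}h_1-U_{p^2}h_1)$$
is an element $H\in\widetilde V$ satisfying (8). ∎

For $h\in V$ and $H\in\widetilde V$, let $\mathcal E(h,H)$ be the set of primes $p\nmid N$ satisfying (8). Let $\mathcal E_0$ be the union of the sets $\mathcal E(h,H)$ over the finitely many pairs for which $\mathcal T(h)$ is infinite.

For $t\in\mathcal T(h)$, let $n_t=n_t(h)$ be the least positive integer $ts^2$ with $a(h;n_t)\ne0$. Since $\ell$ is odd, $a(h;n_t)\neq-a(h;n_t)$. So for each pair $(h,H)$ there are signs $\sigma_t$ such that
$$\left(\tfrac tp\right)=\sigma_t\qquad\text{for all }t\in\mathcal T(h)\text{ and all }p\in\mathcal E(h,H)\text{ with }p\nmid n_t.\tag{9}$$
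For every $i$, an infinite $\mathcal T(h)$ contains $i$ elements that are independent modulo squares. By (9) and Dirichlet's theorem, $\mathcal E(h,H)$ then has upper density at most $2^{-i}$. Hence **$\mathcal E_0$ has density zero**. We will use this to prove Theorem 4, which in turn gives a much stronger bound.

## 6. The determinant argument

**Proposition 6.1.** *Let $p>\max(N,\kappa)$ be prime, and let $g=\sum c(u)q^{u/p}\in M_k(\Gamma_1(N)\cap\Gamma^0(p))$ satisfy $\min_{p\nmid u}v(c(u))=0$. Then $v(c(u))=0$ for at least $(p-1)/12-2$ integers $u\le C\kappa\,p^2\log p$ prime to $p$. Here $C$ is an absolute constant.*

*Proof.* For $r\in\mathbb F_p^\times$, let $u_r$ be the least $u\equiv r\pmod p$ with $v(c(u))=0$. Put $u_r=\infty$ if there is none. By (7), which holds for any such $g$, there is a set $\mathcal R$ of $R=(p-1)/2$ classes on which $u_r$ is finite. Lemma 2.1, applied to $g^{(r)}$, gives the crude bound
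$$u_r\le\kappa p\,|\mathrm{SL}_2(\mathbb F_p)|<p^5\qquad(r\in\mathcal R).$$

*Step 1: an auxiliary prime.* For distinct $r,r'\in\mathcal R$, the nonzero integer $u_r-u_{r'}$ has at most four prime factors exceeding $p$. Average over the first $p$ primes exceeding $p$. One of them, say $w\ll p\log p$, divides $u_r-u_{r'}$ for at most $4R^2/p<2R$ ordered pairs $r\ne r'$. By Cauchy–Schwarz, the $u_r$ with $r\in\mathcal R$ occupy at least $R^2/(R+2R)=R/3$ classes modulo $w$. Put $\rho=\lceil R/3\rceil$.

*Step 2: a matrix of modular forms.* Let $G(\tau)=g(\tau/w)$. If $\gamma\in\Gamma_1(N)\cap\Gamma^0(pw)$ has lower right entry $d$, the theta multiplier gives $G|\gamma=\left(\frac dw\right)G$. Thus $G\in M_k(\Gamma_{pw})$. The group $\mathrm{SL}_2(\mathbb F_p)\times\mathrm{SL}_2(\mathbb F_w)$ acts on this space. Lower triangular matrices in the first factor fix $G$, and those in the second multiply it by $\pm1$.

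The elements $(\mathsf t,1)$ and $(1,\mathsf t)$ are represented by integer translations. They multiply $q^{u/pw}$ by $\zeta^u$ and $\xi^u$, where $\zeta$ and $\xi$ are primitive $p$th and $w$th roots of unity. Put
$$J=G|(\mathsf t,1)-G=\sum_{p\nmid u}(\zeta^u-1)\,c(u)\,q^{u/pw}.$$
The factors $\zeta^u-1$ are units, so $v(J)=0$. Consider the matrix
$$A=\big(J|(x,y)\big)_{x\in\mathrm{SL}_2(\mathbb F_p),\ y\in\mathrm{SL}_2(\mathbb F_w)} .$$
Its entries are holomorphic forms, and they are integral by (Q). The group $\Gamma_1(N)$ acts on $A$ by permuting rows and columns.

Each column of $A$ is, up to sign, one of the columns indexed by the $\mathsf t^{b'}$ and $\mathsf s$. For the rows, let $[x]\in\mathbb P^1(\mathbb F_p)$ denote the first row of $x$. The vector $(G|(x,y))_y$ depends only on $[x]$, so row $x$ of $A$ depends linearly on the divisor $[\mathsf tx]-[x]$. The divisors for $x=\mathsf t^b$ and $x=\mathsf s$ generate all divisors of degree zero. So each row of $A$ is a $\mathbb Z$-linear combination of those rows.

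Thus $A=Y_1A'Y_2$ with integer matrices $Y_1,Y_2$, where $A'$ is the $p\times w$ block
$$A''=\big(J|(\mathsf t^b,\mathsf t^{b'})\big)_{b,b'}$$
bordered by one more row and one more column of $A$.

Let $J_{r,s}$ be the part of $J$ with $u\equiv r\pmod p$ and $u\equiv s\pmod w$. Then
$$A''=(\zeta^{br})_{b,r}\cdot(J_{r,s})_{r,s}\cdot(\xi^{sb'})_{s,b'} .\tag{10}$$
The outer matrices have invertible reductions, since $\ell\nmid pw$.

*Step 3: $\bar A$ has a nonzero minor of size $\rho$.* Choose $\rho$ classes $r\in\mathcal R$ whose $u_r$ are distinct modulo $w$. Take the submatrix of $(\bar J_{r,s})$ with these rows and with the corresponding columns $s=u_r\bmod w$. In each row, the diagonal entry has strictly smaller order than every other entry. So the diagonal product is the unique term of least order in the determinant, which is therefore nonzero. By (10), $\bar A$ has rank at least $\rho$.

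*Step 4: some minor has small order.* Let $D$ be a minor of $A$ of size $\rho$ with $\bar D\ne0$. It is a form of weight $\rho k$ on $\Gamma_{pw}$, and its conjugates are again minors of $A$, up to sign. By Lemma 2.1,
$$\text{some minor of }A\text{ of size }\rho\text{ has order at most }\rho\kappa.\tag{11}$$

*Step 5: comparison.* Let $Z$ be the number of $r\in\mathbb F_p^\times$ with $u_r\le2\kappa pw$. Outside these $Z$ rows, every entry of $(\bar J_{r,s})$ has order greater than $2\kappa$. By Step 2 we can therefore write $\bar A=A_0+A_1$, where:

- the entries of $A_0$ have nonnegative order, and $\operatorname{rank}A_0\le Z+2$;
- the entries of $A_1$ have order greater than $2\kappa$.

The extra $2$ accounts for the border of $A'$.

Expand a minor of size $\rho$ multilinearly in its rows. Terms using more than $Z+2$ rows of $A_0$ vanish. So every such minor has order at least $2\kappa(\rho-Z-2)$. Comparing with (11) gives
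$$Z\ge\rho/2-2\ge(p-1)/12-2 .$$
Since $w\ll p\log p$, these $Z$ integers $u_r$ are as required. ∎

**Proof of Theorem 4.** Let $p\notin\mathcal E_0$ be large. By Lemma 5.2, $a(f;pu)\not\equiv0$ for some $u$ prime to $p$. Apply Proposition 6.1 to $(U_pf)(\tau/p)$, divided by such a coefficient of least valuation. We obtain $\gg p$ multiples $n$ of $p$ with $n\ll p^3\log p$ and $a(f;n)\not\equiv0$.

Take $y=c(X/\log X)^{1/3}$ with $c>0$ small. Since $\mathcal E_0$ has density zero, there are $\gg y/\log y$ such primes $p$ in $(y,2y]$. All the resulting $n$ are at most $X$. Each arises from at most three primes $p$, because $X<y^4$ for large $X$. So their number is
$$\gg y^2/\log y\gg X^{2/3}(\log X)^{-5/3}.\qquad∎$$

**Proposition 6.2.** *The set $\mathcal E_0$ has $O_\varepsilon(x^{1/3+\varepsilon})$ elements up to $x$.*

*Proof.* We use two published inequalities.

- Heath-Brown's quadratic large sieve [HB, Theorem 1] gives, for complex numbers $b_n$ supported on squarefree $n\le x$,
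$$\sum_{2<p\le x}\Big|\sum_n b_n\left(\tfrac np\right)\Big|^2\le x^{1+o(1)}\sum_n|b_n|^2 .$$
Here odd and even $n$ are treated separately.
- Bonami's inequality [OD, Theorem 9.21] states that a real polynomial $\Phi$ of degree at most $\omega$ in independent uniform signs satisfies $\mathbb E\,\Phi^{2j}\le(2j-1)^{j\omega}(\mathbb E\,\Phi^2)^j$.

It suffices to treat one set $\mathcal E(h,H)$ with $\mathcal T(h)$ infinite. Fix a small $\alpha>0$, let $x$ be large, and put $X=x^\alpha$. A class $t$ contains at most $\sqrt{X/t}$ integers up to $X$. So Theorem 4 gives
$$\sum_{t\in\mathcal T(h),\ n_t\le X}t^{-1/2}\gg X^{1/6}(\log X)^{-5/3}.$$
Hence, for some power of two $Y\le X$, the set $\mathcal D=\{t\in\mathcal T(h): n_t\le X,\ Y\le t<2Y\}$ satisfies
$$|\mathcal D|\ge Y^{1/2}X^{1/6}(\log X)^{-3}\ge Y^{2/3}(\log X)^{-3}.$$
Since $|\mathcal D|\le Y$, the first inequality also gives $Y\ge X^{1/4}$.

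Let $j$ be the largest integer with $(2Y)^j\le x$. Then $1\le j\le4/\alpha$ and $Y^j\gg_\alpha x^{1-\alpha}$. Therefore
$$|\mathcal D|^j\ge x^{2(1-\alpha)/3-o(1)}.$$

Attach an independent uniform sign $z_r$ to each prime $r$, and put $z_n=\prod_{r\mid n}z_r$ for squarefree $n$. With the signs $\sigma_t$ from (9), write
$$\Phi=\sum_{t\in\mathcal D}\sigma_tz_t,\qquad \Phi^j=\sum_{n\le x\text{ squarefree}}b_nz_n .$$
The degree of $\Phi$ is $O(\log x/\log\log x)$. By orthogonality and Bonami's inequality,
$$\sum b_n^2=\mathbb E\,\Phi^{2j}\le x^{o(1)}|\mathcal D|^j .$$

Let $p\in\mathcal E(h,H)$ with $p>X$, and specialize $z_r=\left(\frac rp\right)$ for $r\le X$. By (9), $\Phi=|\mathcal D|$, so $\sum b_n\left(\frac np\right)=|\mathcal D|^j$. By the large sieve, the number of such $p\le x$ is at most
$$x^{1+o(1)}|\mathcal D|^{-j}\le x^{1/3+2\alpha/3+o(1)}.$$
There are at most $x^\alpha$ primes $p\le X$, and $\alpha$ is arbitrarily small. ∎

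## 7. Proofs of Theorems 2 and 3 and Corollary 5

**Proof of Theorem 2.** Enlarge $N$ so that $4\ell\mid N$, and put the primes dividing $N$ into $\mathcal E$. Induction on $j$ using (2) gives
$$a(f;p^{2j}n)=a(P_j^\sigma f;n)\qquad\text{if }p^2\nmid n\text{ and }\left(\tfrac np\right)=\sigma.\tag{12}$$
In case (b), every element of $p^m\mathbb Z+\beta$ has the form $p^{2j}n$, with $n$ as in (12) and $n/\beta\in\mathbb Q_p^{\times2}$. This proves sufficiency in (b). Sufficiency in (a) is trivial.

For necessity, we may assume that $f$ has some congruence of step prime to $N$, since otherwise there is nothing to prove. By Proposition 3.2, replace $f$ once and for all by a holomorphic form. Part (a) is then Lemma 2.3.

Add to $\mathcal E$ the set $\mathcal E_0$. Also add the finitely many primes dividing some $n_t(h)$, where $h\in V$ has finite $\mathcal T(h)$ and $t\in\mathcal T(h)$. Proposition 6.2 gives the required bound for $\mathcal E$.

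Let $p\notin\mathcal E$, and suppose the congruence in (b) holds. By (12), $h=P_j^\sigma f\in V$ has a congruence on $p^{m-2j}\mathbb Z+\beta/p^{2j}$. Since $p\notin\mathcal E_0$, Lemma 5.2 shows that $\mathcal T(h)$ is finite.

Suppose $t\in\mathcal T(h)$ and $t/\beta\in\mathbb Q_p^{\times2}$. As $p\nmid n_t$, the integer $\beta/p^{2j}$ is prime to $p$ and lies in the square class of $n_t$ modulo $p^{m-2j}$. Lemma 2.2 then gives $a(h;n_t)=0$, a contradiction. ∎

**Proof of Theorem 3.** Discard the primes dividing $2MN$ or the norm of $\mathfrak m$. For each class $\beta_0$ modulo $M$, we must study congruences of $F=f_{\beta_0,M}$ on progressions $p^m\mathbb Z+\beta$.

Say that $\beta$ has *type $0$* if $p^m\mid\beta$. Otherwise it has *type* $(e,\epsilon)$, where $e=v_p(\beta)<m$ and $\epsilon=\left(\frac{\beta/p^e}p\right)$. By Lemma 2.2, for a given $p$ the validity of the congruence depends only on the type.

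So $P(f,M,m)$ is a finite union, over $\beta_0$ and types, of finite intersections over the prime-power factors of $\mathfrak m$. Frobenian sets are closed under both operations, as are sets that are frobenian up to $O_\varepsilon(x^{1/3+\varepsilon})$ exceptions. We may therefore fix $F$, a type and a prime-power modulus.

If $k\notin\mathbb Z$ and $\ell=2$, then $\theta\equiv1$ by our hypothesis on $\mathfrak m$. We then replace $F$ by the integral weight form $F\theta$.

If $F$ has no congruence of step prime to its enlarged level, the set in question is finite. Otherwise Proposition 3.2 lets us take $F$ holomorphic of weight at least $3$. For type $0$, Lemma 2.3 shows that the condition is $F\equiv0$, independently of $p$.

Consider type $(e,\epsilon)$. Put $h_p=T_{p^e}F$ in integral weight, and $h_p=P_j^\sigma F$ in half-integral weight; the type determines $j$ and $\sigma$. By Lemma 2.4, $p\mapsto h_p$ is a frobenian function with values in the finite set $V$.

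By Theorem 1, or by Theorem 2 for $p\notin\mathcal E$, the congruence depends only on $h_p$ and on the symbols $\left(\frac tp\right)$ for $t$ in a fixed finite set. This is a frobenian condition. Chebotarev's theorem gives the rational natural density. ∎

**Proof of Corollary 5.** Let $f=1/\eta(24\tau)=\sum p\left(\frac{n+1}{24}\right)q^n$. It is an eigenform of the diamond operators at level $576$. For $\delta\in\{0,\pm1\}$, let $f_\delta$ be the part of $f$ with $\left(\frac{-n}\ell\right)=\delta$. We use the following facts from [AB, §§2–3], which rest on work of Kiming–Olsson, Ahlgren–Boylan and Dicks:

> For $\delta\in\{0,-1\}$, the series $f_\delta$ is congruent modulo $\ell$ to a cusp form of half-integral weight. The set $\mathcal T(f_\delta)$ is infinite unless $\delta=0$ and $\ell\in\{5,7,11\}$.

The excluded cases are Ramanujan's congruences. Part 2 follows by applying Theorem 4 to the cusp form congruent to $f_{-1}$.

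For part 1, suppose $p(\ell Q^2n+\beta)\equiv0\pmod\ell$ for all $n$, where $Q\nmid6\ell$. Put $\delta=\left(\frac{1-24\beta}\ell\right)$. Since $f$ is supported on $n\equiv-1\pmod{24}$, it has a congruence on $\ell Q^2\mathbb Z+24\beta-1$. Apply Lemma 2.2 with all $d$ prime to $6\ell$ that satisfy $d\equiv1\pmod{Q^2}$. It shows that $f_\delta$ has a congruence on $Q^2\mathbb Z+24\beta-1$.

Lemma 3.1 excludes $\delta=1$, because $f_1$ contains the term $q^{-1}$. Outside Ramanujan's cases, $\mathcal T(f_\delta)$ is therefore infinite. Apply Theorem 2 to $f_\delta$ with $m=2$, so that $j=0$ in case (b). It forces $Q$ into the exceptional set of $f_\delta$. ∎
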